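# Dispersion for the Fibonacci Hamiltonian, and absolutely continuous spectrum in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fibonacci Hamiltonian satisfies a power-law $\ell^1\to\ell^\infty$ dispersive estimate for every positive coupling and every phase, with no averaging in time or phase. We also prove that the square Fibonacci Hamiltonian on $\mathbb Z^2$ has purely absolutely continuous spectrum for all small couplings and all phases.

## 1. Results

Let $\varphi=(1+\sqrt5)/2$. The Fibonacci subshift $\Omega\subset\{0,1\}^{\mathbb Z}$ is the closure of the set of sequences $\chi_{[1-1/\varphi,1)}(n/\varphi+x \bmod 1)$, $x\in\mathbb R$. For $V>0$ and $\omega\in\Omega$ put
$$(H_{V,\omega}u)(n)=u(n+1)+u(n-1)+V\omega(n)u(n).$$
The spectrum $\Sigma=\Sigma_V$ is a Cantor set of measure zero, independent of $\omega$, and it is purely singular continuous. Let $\mu_{n,m}$ be the spectral measure of the pair $\delta_n,\delta_m$, and let $\mu_n=\mu_{n,n}$.

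**Theorem A.** *For every $V>0$ there are $C,\rho>0$ such that, for all $\omega\in\Omega$ and $t\in\mathbb R$,*
$$\|e^{-itH_{V,\omega}}\|_{\ell^1(\mathbb Z)\to\ell^\infty(\mathbb Z)}\le C(1+|t|)^{-\rho}.$$

In particular, every $\mu_n$ and the density of states measure have power Fourier decay.

The $d$-dimensional Fibonacci Hamiltonian is $\Delta+\sum_{i=1}^dV_i\,\omega_i(n_i)$ on $\ell^2(\mathbb Z^d)$, where $\Delta$ is the adjacency operator and $\omega_i\in\Omega$.

**Theorem B.** *This operator has purely absolutely continuous spectrum, for all $\omega_1,\dots,\omega_d$, in each of the following cases.*

1. *$d\ge2$ and $0<V_1,V_2<V_0$, where $V_0>0$ is an absolute constant.*
2. *$d\ge 2$, $V_1>0$ is arbitrary, and $V_2>0$ is small enough in terms of $V_1$.*
3. *$V_1=\dots=V_d=V>0$ is arbitrary and $d>1/(2\rho(V))$.*

The proofs also give information about the individual spectral measures.

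**Theorem C.** *For every $V>0$ there is $C$ such that $\mu_n([E-2r,E+2r])\le C\mu_n([E-r,E+r])$ for all $\omega$, $n$, $E\in\Sigma$ and $r>0$. For every $s<1$, all $\mu_n$ have finite $s$-energy once $V$ is small enough.*

We do not obtain explicit values of $\rho$ or $V_0$.

### Previous results

Power decay of *time averages* of $|\widehat\mu_n|^2$ follows from work of Strichartz, Last, Jitomirskaya–Last and Damanik–Killip–Lenz [St, La, JL, DKL]. The first estimate without time averaging is due to Leclerc [Le]. It concerns the *phase average* of $\widehat\mu_0$ at *small* $V$. The July 2025 version of [Le] conjectures a phase-averaged dispersive estimate and describes the individual spectral measures as out of reach. Theorem A implies that conjecture and removes both restrictions.

Among almost periodic operators, dispersive estimates are known for periodic potentials [DFY], small analytic quasiperiodic potentials [BZ], and rapidly approximated limit-periodic potentials [BDFY]. All of these have absolutely continuous spectrum. For singular continuous spectrum, [BDFY] obtains dispersion along a subsequence of times.

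For $d=2$ and small coupling, Damanik and Gorodetski showed that the spectrum is an interval [DG2]. Damanik, Gorodetski and Solomyak showed that the *density of states* is absolutely continuous for *almost every* small pair $(V_1,V_2)$ [DGS]; see also [DG3]. This does not determine the spectral type, and it does not cover $V_1=V_2$. Absolute continuity for prescribed convolutions of measures generated by iterated function systems was recently obtained in [AC]. The measures $\mu_n$ are not known to be of that kind.

To my knowledge, Theorem A is the first dispersive estimate valid at all times for an ergodic Schrödinger operator with singular spectrum. Theorem B likewise appears to be the first proof of absolutely continuous spectrum for the square Fibonacci Hamiltonian at nonzero couplings.

### Method

At time $t$ we cut $\Sigma$ into pieces of size $\eta/t$, where $\eta$ is a small power of $t$. After rescaling, many pieces carry almost the same matrix-valued measure, and they differ only in their exact lengths. We show that these lengths are evenly spread at relative precision $1/\eta$. The sum over pieces at one fixed time is therefore controlled by a time average, where decay is classical.

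Deducing Fourier decay from the distribution of contraction ratios is an idea from [Li, ARW]. The use of the temporal distance function and the Anosov cocycle follows [HK, TZ, Le]. The cancellation argument is Dolgopyat's [Do], in a form close to that of Dyatlov–Jin [DJ]. No result of these papers is assumed.

## 2. Known facts

Implicit constants depend on $V$ and on auxiliary exponents such as $s,\varepsilon$. They never depend on $\omega$, sites, energies, levels or words. We write $\theta$ for a constant in $(0,1)$, $\|\cdot\|_I$ for the norm of $\ell^2(I)$, and $\mathbb D_r=\{z\in\mathbb C:|z|<r\}$. The *Cauchy data* of a sequence $u$ at $n$ are $(u(n),u(n-1))^T$. Finally, $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$.

**(F1)** [DL] Put $\mathbf s_{-1}=0$, $\mathbf s_0=1$ and $\mathbf s_{j+1}=\mathbf s_j\mathbf s_{j-1}$. For each $\omega$ and $j\ge0$, $\mathbb Z$ is partitioned into intervals, called *$j$-blocks*, on which $\omega$ reads $\mathbf s_j$ (type 1) or $\mathbf s_{j-1}$ (type 0). The partitions are nested according to the recursion, and the sequence of types belongs to $\Omega$. Elements of $\Omega$ are balanced: the numbers of ones in two factors of equal length differ by at most one. We write $B_j(n)$ for the $j$-block containing $n$.

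**(F2)** [Su] Let $M_j(E)$ be the transfer matrix across $\mathbf s_j$, so that $M_{j+1}=M_{j-1}M_j$. Put $x_j=\operatorname{tr}M_j$ and $\gamma_j=(x_{j+1},x_j,x_{j-1})$. Then $\gamma_{j+1}=T\gamma_j$, where $T(x,y,z)=(xy-z,x,y)$, and $\gamma_j$ lies on
$$S_V=\{x^2+y^2+z^2-xyz=4+V^2\}.$$
Equivalently, the commutator of $M_j$ and $M_{j-1}$ has trace $2+V^2$. A real $E$ lies in $\Sigma$ if and only if $(\gamma_j(E))_{j\geq0}$ is bounded. In that case $\min(|x_j|,|x_{j+1}|)\le2$ and $|x_j|\le2+V$ for $j\ge2$.

**(F3)** [Cas, DG1, Can, DGY] For every $V>0$, the set $\Lambda\subset S_V$ of points with bounded full orbit is a transitive, locally maximal, hyperbolic Cantor set. Points with bounded forward orbit lie on its stable manifolds. The curves $\gamma_j$ are transverse to these manifolds. The map $T$ reverses the area form $dy\wedge dz/(2x-yz)$.

**(F4)** (Fricke–Vogt; see [Go].) A pair $A,B\in SL_2(\mathbb C)$ has a common eigenvector exactly when its commutator has trace $2$. On the remaining pairs, the map $(A,B)\mapsto(\operatorname{tr}AB,\operatorname{tr}A,\operatorname{tr}B)$ is a holomorphic principal bundle for conjugation by $PSL_2(\mathbb C)$. In particular it has local sections, and the action is proper. Every word in $A^{\pm1},B^{\pm1}$ is a linear combination of $I,A,B,AB$ whose coefficients are polynomials in the three traces.

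## 3. The local size of spectral measures

Let $\mathcal S_E$ be the space of complex solutions of $Hu=Eu$, with $E$ real. Fix an interval $I=[p,p')$ containing at least two integers. Let $\lambda^2$ be the determinant of the form $\|u\|_I^2$ in Cauchy data, and put $|u|_I=\lambda^{-1/2}\|u\|_I$. Orthonormal bases for $|\cdot|_I$ have Wronskian of modulus one.

For any sequence $\psi$, let $\psi^{[n]}\in\mathcal S_E$ have the same Cauchy data as $\psi$ at $n$. The next lemma is a variant of the Jitomirskaya–Last comparison [JL].

**Lemma 3.1.** *Suppose $|\zeta-E|\le C_0/\lambda$ and $(H-\zeta)\psi=f$ on $I$. For $p\le n\le p'$, with constants depending only on $C_0$,*
$$\|\psi\|_I\lesssim\sqrt\lambda\,|\psi^{[n]}|_I+\lambda\|f\|_I,\qquad \sqrt\lambda\,|\psi^{[n]}|_I\lesssim\|\psi\|_I+\lambda\|f\|_I .$$

*Proof.* Let $k_m\in\mathcal S_E$ satisfy $k_m(m)=0$ and $k_m(m+1)=1$. Up to sign, evaluation at $m$ is the Wronskian with $k_m$. So it has norm $|k_m|_I$, and $\sum_{m\in I}|k_m|_I^2=2\lambda$. Moreover,
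$$\psi^{[m+1]}-\psi^{[m]}=\big((\zeta-E)\psi(m)+f(m)\big)k_m,\qquad \psi(m)=\psi^{[m]}(m)=\psi^{[m+1]}(m).$$
Gronwall's inequality gives $\max_m|\psi^{[m]}|_I\le e^{2C_0}(|\psi^{[n]}|_I+\sqrt{2\lambda}\|f\|_I)$, which implies the first bound. Cauchy–Schwarz gives $\|\psi-\psi^{[n]}\|_I\le2\lambda\|(\zeta-E)\psi+f\|_I$, which implies the second. ∎

Let $Q_j(v)$ be the squared $\ell^2$ norm, over an occurrence of $\mathbf s_j$, of the solution with Cauchy data $v$ at its left end. Put
$$\lambda_j=\sqrt{\det Q_j},\qquad |v|_j^2=Q_j(v)/\lambda_j .$$
These depend on $E$. Parts (a) and (b) below follow ideas of [IT, DKL].

**Lemma 3.2.** *Let $E\in\Sigma$ and $j\ge6$.*

*(a) $M_j^{\pm1}$ and $M_{j-1}^{\pm1}$ are bounded for $|\cdot|_j$, and $Q_{j\pm1}\asymp Q_j$. The constants are uniform for $V\le1$.*

*(b) A solution $u\in\mathcal S_E$ has comparable norms on adjacent $j$-blocks, and on $B_j(n)$ and $B_{j+1}(n)$. Also $\|u\|^2_{B_j(n)}\lesssim\theta^{l}\|u\|^2_{B_{j+l}(n)}$.*

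*(c) $\lambda_j\asymp|\gamma_j'(E)|$.*

*Proof.* (a) For $i'>i\ge1$, the word $\mathbf s_{i'}\mathbf s_i$ is a prefix of $\mathbf s_{i'+1}$. Hence $Q_i\circ X\le Q_{i+4}$ for $X=I,M_{i+1},M_{i+2},M_{i+3}$. By (F4) and the trace bound, $Q_i\circ X\lesssim Q_{i+4}$ for every word $X$ of bounded length in $M_{i+1}^{\pm1},M_{i+2}^{\pm1}$.

The form $Q_{i+4}$ is a sum of eight forms $Q_i\circ X'$ or $Q_{i-1}\circ X'$ with such words $X'$, and $Q_{i-1}\le Q_i$. Therefore $Q_{i+4}\circ X\lesssim Q_{i+4}$. Finally, $Q_j\le Q_{j+1}=Q_j+Q_{j-1}\circ M_j\lesssim Q_j$ for $j\geq5$.

(b) Comparability follows from (a). The block $B_{j+2}(n)$ contains $B_j(n)$ and an adjacent $j$-block. So every two levels the squared norm grows by at least a fixed factor greater than one.

(c) Differentiating the product gives $M_i^{-1}M_i'=-JQ_i$. Thus $x_i'=-\operatorname{tr}(M_i^0JQ_i)$, where $M_i^0$ is the traceless part of $M_i$. Work in a unimodular basis orthonormal for $|\cdot|_j$. The bound $|\gamma_j'|\lesssim\lambda_j$ follows from (a).

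Choose $i\in\{j-1,j\}$ with $|x_i|\le2$. The symmetric matrix $M_i^0J$ has determinant $1-x_i^2/4\ge0$, so it is semidefinite. Hence $|x_i'|\asymp\lambda_j\|M_i^0\|$. Finally $\|M_i^0\|\gtrsim1$, since the commutator of $M_i$ with a bounded matrix has trace $2+V^2$. ∎

Define
$$\kappa_j(n,E)=\sup_{0\ne u\in\mathcal S_E}\frac{|u(n)|^2}{\|u\|^2_{B_j(n)}} .$$

**Proposition 3.3.** *For $E\in\Sigma$ and $j\ge6$,*
$$\mu_n([E-\lambda_j^{-1},E+\lambda_j^{-1}])\asymp\kappa_j(n,E).$$

*Proof.* Let $I$ be the union of $B_j(n)$ and its two neighbours, and let $\zeta=E+i/\lambda_j$. Let $\psi_\pm$ solve $H\psi=\zeta\psi$, be square summable at $\pm\infty$, and satisfy $|\psi_\pm^{[n]}|_I=1$. Take a real $|\cdot|_I$-orthonormal basis $u_1,u_2$ with $u_2(n)=0$, and write $\psi_\pm^{[n]}=\alpha_\pm u_1+\beta_\pm u_2$.

By Green's identity, the numbers $\operatorname{Im}(\alpha_\pm\bar\beta_\pm)$ have opposite signs, and their moduli are
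$$\lambda_j^{-1}\sum_{m\ge n}|\psi_+(m)|^2\qquad\text{and}\qquad\lambda_j^{-1}\sum_{m<n}|\psi_-(m)|^2 .$$
These moduli are at most $1$. They are $\gtrsim1$ by Lemma 3.1, applied on $I$ and on the neighbouring blocks. It follows that $|\alpha_\pm|\asymp1$ and that the Wronskian of $\psi_+,\psi_-$ has modulus $\asymp1$. The formula for the Green function in terms of $\psi_\pm$ gives
$$\int\frac{d\mu_n(E')}{|E'-\zeta|^2}=\|(H-\zeta)^{-1}\delta_n\|^2\asymp\lambda_ju_1(n)^2\asymp\lambda_j^2\kappa_j. \tag{3.1}$$
This proves the upper bound.

For $6\le i\le j$, let $a\le b$ be the eigenvalues of $\|\cdot\|^2_{B_j(n)}$ relative to $\|\cdot\|^2_{B_i(n)}$ on $\mathcal S_E$. Then $ab\asymp(\lambda_j/\lambda_i)^2$, $a\gtrsim\theta^{i-j}$ and $\kappa_i\le b\kappa_j$. Hence
$$\lambda_i^2\kappa_i\lesssim\theta^{j-i}\lambda_j^2\kappa_j .$$
By the upper bound, the region $\lambda_{i+1}^{-1}<|E'-E|\le\lambda_i^{-1}$ contributes $O(\lambda_i^2\kappa_i)$ to (3.1). The region $|E'-E|>\lambda_6^{-1}$ contributes $O(1)=O(\lambda_6^2\kappa_6)$.

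So, for a large fixed $l$, at least half of (3.1) comes from $|E'-E|\le\lambda_{j-l}^{-1}$. This interval therefore has measure $\gtrsim\kappa_j\asymp\kappa_{j-l}$. Replace $j$ by $j+l$. ∎

The numbers $\lambda_j$ grow exponentially with bounded ratios, and $\kappa_{j+1}\asymp\kappa_j$. This proves the doubling assertion of Theorem C.

## 4. Nonlinearity of the trace map

### 4.1. A Birkhoff invariant

By Moser's theorem [Mo], an analytic area-preserving map near a hyperbolic fixed point takes the form
$$(z,y)\mapsto(zG(zy),\,y/G(zy))$$
in suitable analytic area-preserving coordinates. Its first Birkhoff invariant is $\beta=G'(0)/G(0)$.

**Lemma 4.1.** *For every $V>0$, the map $T^2|_{S_V}$ has a fixed point $\mathbf x\in\Lambda$ with $\beta\ne0$.*

*Proof.* The notation in this proof is local to it. We use a version of the Thurston–Fock shear coordinates. Choose $k>1$ with $k-1/k=V$, and put
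$$\Psi_k(a,b)=(X,Y,Z)=\Big(kab^2-ka-\frac1{ka},\ \ ab+\frac1{ab}-\frac ab,\ \ kb+\frac1{kb}-\frac1{ka^2b}\Big).$$
Direct expansion shows that $\Psi_k$ takes values in $S_V$ and that
$$T\Psi_k(a,b)=\Psi_{1/k}\big(b,\,ka(b-1/b)\big),\qquad ab\,\frac{\partial(Y,Z)}{\partial(a,b)}=2X-YZ .$$

Put $a=e^{u_*+u}$ and $b=e^{v_*+v}$, where $2\sinh u_*=k$ and $2\sinh v_*=1/k$. Then $T^2$ becomes
$$u'=u+g(v),\qquad v'=v+f(u'),$$
with
$$f(u)=\log\frac{\sinh(u_*+u)}{\sinh u_*},\qquad g(v)=\log\frac{\sinh(v_*+v)}{\sinh v_*}.$$
The origin corresponds to a fixed point $\mathbf x$ of $T^2$. At such a point $Z=X$ and $XY=X+Y$, so $2X-YZ=X-Y$. This is nonzero, because $(0,0,0)$ and $(2,2,2)$ are not on $S_V$. Thus $(u,v)$ are coordinates near $\mathbf x$.

Write $f=pu+f_2u^2+f_3u^3+\cdots$ and $g=qv+g_2v^2+g_3v^3+\cdots$. Then
$$p=\sqrt{1+4/k^2},\quad q=\sqrt{1+4k^2},\quad f_2=\frac{1-p^2}{2},\quad f_3=\frac{p(p^2-1)}3,$$
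and $g_2,g_3$ are given by the same formulas with $q$ in place of $p$. With $r=pq$ we have $r^2=25+4V^2$ and $p^2+q^2=r^2-15$. The multipliers at the origin are $m^{\pm2}$, where $\delta=m-1/m=\sqrt r$. Put $\varsigma=m+1/m$ and $\varrho=p/\delta$.

Suppose $\beta=0$. Modulo terms of degree at least four, the normal form is then $R^2$, where $R(z,y)=(mz,y/m)$. Write $u=U(z,y)$ and $v=W(R(z,y))$. To the same order,
$$W\circ R-W\circ R^{-1}=f(U),\qquad U\circ R-U\circ R^{-1}=g(W).$$
After rescaling $z$ and $y$, the linear parts of $U$ and $W$ are $z+y$ and $\varrho(z-y)$. Let $U_{ij},W_{ij}$ be the coefficients of $z^iy^j$. The quadratic terms give
$$U_{11}=-\frac{2f_2}p,\quad W_{11}=\frac{2g_2\varrho^2}q,\quad U_{20}=\frac{qf_2+\delta\varsigma g_2\varrho^2}{r(r+3)},\quad W_{20}=\frac{\delta\varsigma f_2+pg_2\varrho^2}{r(r+3)}.$$
The terms in $z^2y$ give
$$\delta W_{21}-pU_{21}=2f_2(U_{11}+U_{20})+3f_3,$$
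$$\delta U_{21}-qW_{21}=2g_2\varrho(W_{11}-W_{20})-3g_3\varrho^3 .$$
Add $\varrho$ times the second equation to the first. The left sides cancel, and so do the terms in $f_2g_2$. After division by $p^2$ we obtain $\Theta(p)=\Theta(q)$, where
$$\Theta(p)=\frac{3f_3}{p^2}-\Big(4-\frac2{r+3}\Big)\frac{f_2^2}{p^3}=\frac1{2(r+3)}\Big(p+\frac{2r+4}p-\frac{2r+5}{p^3}\Big).$$
But $p^2+q^2=r^2-15$ gives
$$\Theta(p)-\Theta(q)=\frac{(p-q)(r^2-25)}{2r^3}=\frac{2V^2(p-q)}{r^3}\ne0 .$$
This is a contradiction. ∎

This exact computation replaces the small-$V$ expansion in [Le, §1.4]. By our calculation the terms of order $V^{-2}$ in that expansion cancel, so we do not rely on it.

### 4.2. Coding

We use the standard cross coordinates for analytic hyperbolic sets [Ru, PY].

Fix a large even $N$ and put $F=T^N$. Partition $\Lambda$ into small clopen Markov rectangles indexed by a finite alphabet $\mathcal A$. For large $N$, every letter has at least two successors. By transitivity of $T$, every letter leads to the letter containing $\mathbf x$ or to the letter containing $T\mathbf x$.

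At a point of each rectangle choose analytic area-preserving coordinates $(z,y)$, from a compact family, with axes tangent to $E^u$ and $E^s$. At $\mathbf x$ and $T\mathbf x$ use Moser's coordinates. Magnify all coordinates by one large factor, and take the rectangles much smaller than the charts. Each transition map is then holomorphic and $C^1$-close to a strongly hyperbolic diagonal map.

*Words* $c=c_0\dots c_l$ are always admissible and have length $|c|=l$. In a concatenation $cd$, the last letter of $c$ is identified with the first letter of $d$. A *future* is an infinite word, and $[c]$ is the set of futures beginning with $c$.

The contraction principle and bounded distortion give the following facts. For $(z,y)\in\mathbb D_3^2$ there is a unique orbit segment $(z_i,y_i)_{0\le i\le l}$ through the charts of $c$ with $z_l=z$ and $y_0=y$. Write $z_0=\phi_c(z,y)$ and $y_l=\psi_c(z,y)$. These functions are holomorphic, and real at real points. For $l\ge1$,
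$$|\phi_c|,\ |\psi_c|,\ |\partial_y\phi_c|,\ |\partial_z\psi_c|\le\tfrac1{10}.$$
Preservation of area means that $P_c:=\partial_z\phi_c=\partial_y\psi_c$. With $r_c=|P_c(0,0)|$,
$$|P_c|\asymp r_c,\qquad r_{cd}\asymp r_cr_d,\qquad C_*^{-|c|}\le|P_c|\le10^{-|c|}.$$
A future $b$ defines a stable disc $z=\phi_b(y)$, of slope at most $1/10$.

For large $j$, each point $\gamma_j(E)$ with $E\in\Sigma$ lies on a short stable manifold, so it has a forward itinerary. By (F2) and transversality, the itinerary map is a local homeomorphism from $\Sigma$ to the space of futures. Split $\Sigma$ into clopen pieces mapped homeomorphically onto long cylinders, and apply the inclination lemma. This gives $j_0\ge6$ and a finite set of *roots*, each carrying a letter, with the following properties.

A *rooted word* is a root followed by a word starting with the root's letter. Put $j_k=j_0+Nk$. Energies in $\Sigma$ correspond bijectively to infinite rooted words. A rooted word $w$ of length $k$ defines a cylinder $\Sigma_w\subset\Sigma$ and holomorphic maps $e_w,h_w$ on $\mathbb D_3$, real on the real axis. The map $e_w$ is injective, $|h_w|,|h_w'|\le1/5$, and
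$$\gamma_{j_k}(e_w(z))=(z,h_w(z))$$
in the chart of the last letter of $w$. The energy with code $wb$ corresponds to the intersection of this graph with the stable disc of $b$.

We take $j_0$ so large that all points $\gamma_{j_k}(E)$ are very close to their rectangles. This gives a *separation property*: two such points with different letters are at distance $\gtrsim1$, and so are their images under $F^{\pm1}$.

If $z_0=\phi_c(z,y_0)$ and $y_0=h_w(z_0)$, then $e_{wc}(z)=e_w(z_0)$, $h_{wc}(z)=\psi_c(z,y_0)$, and
$$e_{wc}'(z)=e_w'(z_0)\,\frac{P_c(z,y_0)}{1-h_w'(z_0)\,\partial_y\phi_c(z,y_0)}. \tag{4.1}$$
Put $r_w=|e_w'(0)|$. It follows that
$$|e_w'|\asymp r_w,\qquad r_{wc}\asymp r_wr_c,\qquad |h_{wc}-h_{w'c}|\lesssim r_c. \tag{4.2}$$
By Koebe's theorem, $e_w/r_w$ is uniformly bi-Lipschitz on $\mathbb D_1$. By separation, two energies whose codes have longest common prefix $w$ are at distance $\asymp r_w$. Lemma 3.2(c), Proposition 3.3 and doubling now give
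$$\lambda_{j_k}(E)\asymp r_w^{-1},\qquad\mu_n(\Sigma_w)\asymp\kappa_{j_k}(n,E)\qquad(E\in\Sigma_w,\ |w|=k). \tag{4.3}$$

### 4.3. The temporal distance function

Put
$$\mathcal K_c=P_c^{-1}\,\partial_z\partial_y\log P_c,\qquad K(c)=\mathcal K_c(0,0).$$

**Lemma 4.2.** *We have $\mathcal K_c=K(c)+O(1)$ on $\mathbb D_2^2$, and $K(cd)=K(c)+K(d)+O(1)$. Every letter begins words with arbitrarily large $|K|$.*

*Proof.* Let $|c|,|d|\ge1$. The junction of the orbit segment for $cd$ satisfies $z_1=\phi_d(z,y_1)$ and $y_1=\psi_c(z_1,y)$. Put $\mathsf a=\partial_z\psi_c(z_1,y)$, $\mathsf b=\partial_y\phi_d(z,y_1)$ and $\mathsf n=1-\mathsf{ab}$. Then
$$dz_1=\frac{P_d\,dz+\mathsf bP_c\,dy}{\mathsf n},\qquad dy_1=\frac{\mathsf aP_d\,dz+P_c\,dy}{\mathsf n},\qquad P_{cd}=\frac{P_c(z_1,y)P_d(z,y_1)}{\mathsf n}.$$
By Cauchy's estimates, derivatives of $P_c$ of any fixed order are $O(r_c)$, and likewise for $d$. Also $\partial_z\partial_y\psi_c=\partial_zP_c$ and $\partial_z\partial_y\phi_d=\partial_yP_d$.

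Consequently each of $z_1,y_1,\mathsf a,\mathsf b$ has $z$-derivative $O(r_d)$, $y$-derivative $O(r_c)$ and mixed derivative $O(r_cr_d)$. Applying $\partial_z\partial_y$ to $\log P_{cd}$ and dividing by $P_{cd}$ gives
$$\mathcal K_{cd}(z,y)=\mathcal K_c(z_1,y)+\mathcal K_d(z,y_1)+O(1). \tag{4.4}$$

Let $o(c)$ be the largest oscillation of $\mathcal K_c(\cdot,y)$ on $\mathbb D_2$, over $y\in\mathbb D_2$. Take $|d|=1$ in (4.4). Since $|z_1|\le1/10$, the Schwarz lemma gives $o(cd)\le o(c)/10+O(1)$. So $o$ is bounded. The same argument applies to the $y$ variable, by adding letters on the left. This proves the first two claims.

For the constant word of length $l$ at $\mathbf x$ or $T\mathbf x$, the normal form of $F$ gives
$$\phi_c=G(0)^{-l}z\,\big(1-l\beta G(0)^{-l}zy+\cdots\big),\qquad\beta\ne0 .$$
Hence $K(c)=-2l\beta$. Every letter leads to one of these words, which proves the last claim. ∎

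Let $\sigma(c)$ be the supremum of $r_{c'}(1+|K(c')|)$ over all words $c'$ containing $c$. It does not increase when $c$ is extended. Lemma 4.2 gives $\sigma(c)\asymp r_c(1+|K(c)|)$. It also gives, when $c'$ contains $c$ and $|c'|=|c|+l$,
$$C^{-l}\sigma(c)\lesssim\sigma(c')\lesssim2^{-l}\sigma(c). \tag{4.5}$$

We identify energies with their codes. For $E\in\Sigma_w$ with $|w|=l$, put $\ell_l(E)=\log|e_w'(e_w^{-1}E)|$. For rooted words $w,w'$ of length $k$ with the same last letter, put
$$D_l(w,w';b)=\ell_l(wb)-\ell_l(w'b),\qquad l\ge k .$$

**Proposition 4.3.**

*(a) $D_l$ converges to a limit $D$, and $|D_l-D|\lesssim 2^{-(l-k)}$.*

*(b) Suppose $w,w'$ end with $c$, and let $b,b'\in[d]$ and $l\ge k+|d|$. Then $|D_l(w,w';b)-D_l(w,w';b')|\le C_1\sigma(cd)$, for a constant $C_1\geq2$.*

*(c) Suppose also that $c$ is preceded by different letters in $w$ and $w'$. Then for every $d$ that can follow $c$, there are $b,b'\in[d]$ with $|D(w,w';b)-D(w,w';b')|\gtrsim\sigma(cd)$.*

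*Proof.* Let $cd$ occupy positions $k_1$ to $k_2$ in the four codes $wb,w'b,wb',w'b'$. Let $(z_i,y_i)$ be the orbit coordinates. Changing $b$ to $b'$ moves $(z_{k_1},y_{k_1})$ by $O(r_{cd})$. Changing $w$ to $w'$ moves the graph at position $k_2$ by $O(r_{cd})$ in $C^1(\mathbb D_1)$. It also moves each $(z_i,y_i)$ with $i\ge k_2$ by $O(r_{cd})$.

Apply (4.1) to
$$\ell_l=\ell_{k_1}+(\ell_{k_2}-\ell_{k_1})+(\ell_l-\ell_{k_2}).$$
The last term changes by $O(r_{cd})$ when $w$ changes, uniformly in $l$. Taking $d$ to be an initial segment of $b$ proves (a).

The first term changes by $O(r_{cd})$ when $b$ changes. So does the denominator in (4.1) for the middle term, because $\partial_z\partial_y\phi_{cd}=O(r_{cd})$. Only $\log|P_{cd}(z_{k_2},y_{k_1})|$ remains.

Let $z,z'$ be the values of $z_{k_2}$ for $wb,wb'$. Let $y,y'$ be the values of $y_{k_1}$ for $wb,w'b$. We obtain
$$D_l(w,w';b)-D_l(w,w';b')=\int_{z'}^{z}\!\int_{y'}^{y}\mathcal K_{cd}\,P_{cd}+O(r_{cd}). \tag{4.6}$$
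This proves (b).

In case (c), separation gives $|y-y'|\gtrsim1$. If $b,b'$ differ immediately after $d$, it also gives $|z-z'|\gtrsim1$. The function $P_{cd}$ has constant sign at real points. Hence (4.6) has modulus $\gtrsim\sigma(cd)$, provided $|K(cd)|$ exceeds a suitable constant. If it does not, Lemma 4.2 lets us extend $d$ by boundedly many letters so that it does. By (4.5), this changes $\sigma(cd)$ by a bounded factor. ∎

## 5. A product structure for spectral measures

We may take the charts small enough that (F4) provides a holomorphic section $(X_a^1,X_a^0)$ over a neighbourhood of each closed chart $a$. Let $w$ have length $k$ and last letter $a$. There is a holomorphic $g_w:\mathbb D_3\to SL_2(\mathbb C)$, unique up to sign, such that
$$g_w(z)^{-1}\,(M_{j_k},M_{j_k-1})(e_w(z))\,g_w(z)=(X_a^1,X_a^0)(z,h_w(z)). \tag{5.1}$$
By Lemmas 3.1 and 3.2(a), the pair $(M_{j_k},M_{j_k-1})(e_w(z))$ is bounded for the norm $|\cdot|_{j_k}$ of any energy in $\Sigma_w$. Properness gives $|g_w(z)v|_{j_k}\asymp|v|$. So if $H\psi=e_w(z)\psi$, and $\psi$ has Cauchy data $g_w(z)v$ at the left end of a $j_k$-block $B$, then
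$$\|\psi\|_B^2\asymp|v|^2/r_w. \tag{5.2}$$

Fix $\omega$ and $n$. Write $B^k=B_{j_k}(n)$, and put
$$\mathsf m_{k,l}(E)=\sup_{0\neq u\in\mathcal S_E}\|u\|^2_{B^k}/\|u\|^2_{B^l},\qquad k\le l.$$

**Proposition 5.1.** *For each $k$ and each letter $a$ occurring at position $k$, there is a probability measure $\nu_k^a$ on futures starting with $a$ with the following properties. Write $\nu_k[c]=\nu_k^{c_0}([c])$. Let $|w|=k$, $l=k+|c|$ and $E\in\Sigma_{wc}$.*

*(a) $\sum_{n'\in B^k}\mu_{n'}(\Sigma_{wc})\asymp\mathsf m_{k,l}(E)\asymp\nu_k[c]$.*

*(b) Under $\nu_k^a$, every admissible next letter has conditional probability in $[p_0,1-p_0]$, where $p_0>0$ depends only on $V$.*

*(c) $\mu_n(\Sigma_{wc})\lesssim\mu_n(\Sigma_w)\,\nu_k[c]$.*

*Proof.* The sum $\sum_{n'\in B^k}\kappa_{j_l}(n',E)$ is the trace of $\|\cdot\|^2_{B^k}$ relative to $\|\cdot\|^2_{B^l}$. So (4.3) gives the first comparison in (a).

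The main point is that the prefix does not matter:
$$\mathsf m_{k,l}(wb)\asymp\mathsf m_{k,l}(w'b)\qquad(|w|=|w'|=k). \tag{5.3}$$
We use the fibre bunching argument of [BGV]. Let $\mathfrak g_i:\mathbb C^2\to\mathcal S_E$ send $v$ to the solution with Cauchy data $g\,v$ at the left end of $B^i$. Here $g$ is the matrix in (5.1) for the length-$i$ prefix of $E$, evaluated at the point corresponding to $E$. Put $C_i=\mathfrak g_i^{-1}\mathfrak g_{i+1}$ and $Y_i=C_k\cdots C_{i-1}\in SL_2(\mathbb C)$. By (5.2),
$$\mathsf m_{k,i}\asymp\|Y_i\|^2\lambda_{j_k}/\lambda_{j_i}. \tag{5.4}$$

The matrix $C_i$ is a product of two factors. The first is a word of bounded length in the section at position $i$, determined by the location of $B^i$ in $B^{i+1}$. The second conjugates the section at position $i+1$ to a fixed pair of words in the section at position $i$. By (F4), $\pm C_i$ is therefore a holomorphic function of $(z_{i+1},y_i)$ taken from a finite list. Which function occurs depends only on that location and on the letters at positions $i,i+1$.

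Use primes for the quantities attached to $w'b$. The two orbits lie on a common stable disc from position $k$ on. With suitable signs, we thus have $\|C_i'-C_i\|\lesssim\lambda_{j_k}/\lambda_{j_i}$. By (5.4) and Lemma 3.2(b),
$$Y_{i+1}'Y_{i+1}^{-1}=Y_i'Y_i^{-1}\cdot Y_iC_i'C_i^{-1}Y_i^{-1}=Y_i'Y_i^{-1}\big(I+O(\theta^{i-k})\big).$$
Hence $Y_l'Y_l^{-1}$ is bounded, and so is its inverse. This proves (5.3).

Choose one $w$ of length $k$ ending in $a$. Let $\nu_k^a$ be the normalized restriction of $\sum_{n'\in B^k}\mu_{n'}$ to $\Sigma_w$, read in the coding. Then (5.3) gives (a). Part (b) holds because $\mathsf m_{k,l+1}\asymp\mathsf m_{k,l}$ and each letter has at least two successors. Part (c) follows from (4.3) and $\kappa_{j_l}\le\kappa_{j_k}\mathsf m_{k,l}$. ∎

## 6. The lengths of cylinders are evenly spread

**Lemma 6.1.** *There is $\varepsilon_0>0$ with the following property. Let $|\xi|\ge2$ and $L\ge\log_2|\xi|$. Let $w$ be a rooted word of length $k$. Let $\mathcal X$ be the set of words of length $L$ that can follow $w$ and end with a given letter $a$, and fix $x_*\in\mathcal X$. For every measurable $g$ with $|g|\le1$,*
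$$\sum_{x\in\mathcal X}\nu_k[x]\,\Big|\int e^{i\xi D(wx,wx_*;b)}g(b)\,d\nu^a_{k+L}(b)\Big|\lesssim|\xi|^{-\varepsilon_0}.$$

*Proof.* Write $\nu=\nu^a_{k+L}$ and $\Phi_x=\xi D(wx,wx_*;\cdot)$. We may assume $|\xi|$ is large. Put $q=\lfloor\log|\xi|/\log C_*\rfloor\le L$, so that $|\xi|\sigma(c)\ge1$ whenever $|c|\le q$.

*Step 1: cancellation on binary trees.* Consider a full binary tree of height $h$ whose leaves are words in $\mathcal X$. For an internal vertex $v$, let $c_v$ be the longest common suffix of the leaves below it. Assume the following:

- $|c_v|<q$.
- Leaves below different children of $v$ have different letters just before $c_v$.
- $|c_{v'}|\ge|c_v|+m_0$ for each internal child $v'$ of $v$.

We claim that for a suitable constant $m_0$, and any unimodular coefficients $\alpha_x$,
$$\Big\|2^{-h}\sum_{x\text{ leaf}}\alpha_xe^{i\Phi_x}\Big\|_{L^2(\nu)}\le\theta^h. \tag{6.1}$$

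Let $F_v$ be the average of $\alpha_xe^{i\Phi_x}$ over the leaves below $v$. Let $x_v$ be the leftmost of these leaves, and put $G_v=e^{-i\Phi_{x_v}}F_v$. Put $S_v(d)=C_1|\xi|\sigma(c_vd)$. We choose a small $\epsilon>0$ below. Then, using (4.5), we choose $m_0$ so that $S_{v'}\le\epsilon S_v$ for internal children $v'$.

We construct positive functions $U_v\ge|F_v|$ such that
$$S_v(d)\le\epsilon\ \Longrightarrow\ U_v\text{ is constant on }[d]\ \text{ and }\ \operatorname{osc}_{[d]}G_v\le4S_v(d)U_v. \tag{6.2}$$
At a leaf, $G_v$ is constant and we take $U_v=1$.

Let $v$ have children $0$ and $1$. Then $2G_v=G_0+e^{i\Theta}G_1$, where $\Theta=\xi D(wx_1,wx_0;\cdot)$. Partition the futures into maximal cylinders $[d]$ with $S_v(d)\le1$. On each of them $S_v(d)\gtrsim1$, the functions $U_0,U_1$ are constant, and $\operatorname{osc}G_i\le4\epsilon U_i$. Proposition 4.3 gives $b,b'\in[d]$ with
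$$c_1\le|\Theta(b)-\Theta(b')|\le1,$$
where $c_1>0$ is independent of $\epsilon$.

Consider the maximal cylinders with $S_v\le\epsilon$ that contain $b$ and $b'$. On at least one of them,
$$|G_0+e^{i\Theta}G_1|\le U_0+U_1-\epsilon^2\min(U_0,U_1). \tag{6.3}$$
Indeed, at a point where (6.3) fails, $|G_i|\ge(1-\epsilon^2)U_i$ and the angle between the two summands is $O(\epsilon)$. Suppose it fails at a point of each cylinder. The arguments of $G_0$ and $G_1$ change by $O(\epsilon)$ between these points, and $\Theta$ oscillates by at most $\epsilon$ on each cylinder. So $\Theta(b)-\Theta(b')=O(\epsilon)$ modulo $2\pi$. This is impossible for small $\epsilon$.

In each $[d]$, choose one cylinder on which (6.3) holds, and let $2U_v$ be the right side of (6.3) there. Put $2U_v=U_0+U_1$ elsewhere. Then $4U_v\ge U_0+U_1$. If $S_v(d')\le\epsilon$, then $U_v$ is constant on $[d']$ and
$$\operatorname{osc}_{[d']}G_v\le\tfrac12S_v(d')\,(4\epsilon U_0+4\epsilon U_1+U_1)\le4S_v(d')U_v .$$
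This proves (6.2).

By Cauchy–Schwarz, $U_v^2\le\frac12(U_0^2+U_1^2)$. On the chosen cylinders the same bound holds with the extra factor $\frac12(1+(1-\epsilon^2)^2)<1$. Each chosen cylinder has bounded depth inside its $[d]$, by (4.5). By Proposition 5.1(b), it carries at least a fixed fraction of $\nu[d]$. Therefore
$$\int U_v^2\,d\nu\le\theta^2\int\tfrac12(U_0^2+U_1^2)\,d\nu,$$
and (6.1) follows by induction.

*Step 2: finding a tree.* Call $x$ bad if its integral in the lemma has modulus greater than $|\xi|^{-\varepsilon_0}$. By Proposition 5.1(b), the words with a given suffix of length $q$ have total weight at most $(1-p_0)^q$. If the bad words have at most $(1-p_0)^{-q/2}$ such suffixes, the lemma follows for small $\varepsilon_0$.

Otherwise, arrange these suffixes in a tree by reading them backwards. A tree of depth $q$ and degree at most $\#\mathcal A$ that contains no subdivision of a full binary tree of height $h+1$ has at most
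$$\sum_{i\le h}\binom qi(\#\mathcal A)^i$$
leaves. This follows by induction, since at most one child of the root can support a binary tree of height $h$.

Our tree thus contains a binary tree of height $\gtrsim q$. Keep one branching level out of every $m_0$, and choose a bad word for each remaining leaf. This gives a tree as in Step 1, with $h\gtrsim\log|\xi|$. Choose the $\alpha_x$ so that all the integrals $\int\alpha_xe^{i\Phi_x}g\,d\nu$ are positive. Then (6.1) gives $|\xi|^{-\varepsilon_0}\le\theta^h$, which is false for small $\varepsilon_0$. ∎

**Proposition 6.2.** *For every $\varepsilon>0$ there is an integer $R$ with the following property. Let $\eta\ge2$, $L=\lceil3\log_2\eta\rceil$ and $l\ge k\ge(3R+1)L$. For every future $b$ and every interval $I$ of length $1/\eta$,*
$$\sum_{|w|=k,\ \ell_l(wb)\in I}\mu_n(\Sigma_w)\lesssim\eta^{-1+\varepsilon}.$$
*The sum is over rooted words that can be followed by $b$.*

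*Proof.* We may assume $\eta^\varepsilon\ge2$. Take $R\ge1/(\varepsilon\varepsilon_0)$ and write $\ell(w)=\ell_l(wb)$. Cut $w$ as
$$w=w_0\,x_1y_1d_1\cdots x_Ry_Rd_R,$$
where all pieces have length $L$, except that $d_R$ may be longer. By Proposition 5.1(c),
$$\mu_n(\Sigma_w)\lesssim\mathsf p(w):=\mu_n(\Sigma_{w_0})\prod_{i=1}^R\nu[x_i]\,\nu[y_i]\,\nu[d_i],$$
where each $\nu$ is taken at the starting position of its piece. Fejér's kernel gives
$$\sum_{\ell(w)\in I}\mathsf p(w)\lesssim\frac1\eta\int_{|\xi|\le\eta}\Big|\sum_w\mathsf p(w)e^{i\xi\ell(w)}\Big|\,d\xi .$$
The inner sum is bounded. It suffices to show that it is $O(1/\eta)$ for $\eta^\varepsilon\le|\xi|\le\eta$.

Fix $w_0$, all the $d_i$, and the letters at which $x_i$ meets $y_i$. The pairs $(x_i,y_i)$ then vary independently. Choose a reference word $w^*$ with these fixed data. Let $w^{(i)}$ be $w^*$ with its $i$-th pair replaced by $(x_i,y_i)$. Proposition 4.3(b), applied across the pieces $d_i$, gives
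$$\ell(w)=\ell(w^*)+\sum_i\big(\ell(w^{(i)})-\ell(w^*)\big)+O(2^{-L}).$$
Up to an error $O(\eta^{-2})$ and a unimodular factor, the sum over the pairs is therefore
$$\prod_{i=1}^R\ \sum_{x_i,y_i}\nu[x_i]\,\nu[y_i]\,e^{i\xi\ell(w^{(i)})} .$$

Let $\bar w$ be the part of $w^*$ before $x_i^*$. By Proposition 4.3(a),(b), for every $b'\in[y_i]$,
$$\ell(w^{(i)})=D(\bar wx_i,\bar wx_i^*;b')+(\text{a function of }y_i)+O(2^{-L}).$$
Lemma 6.1 applies, with $g=0$ on the cylinders $[y_i]$ that have the wrong last letter. It bounds each factor by $O(|\xi|^{-\varepsilon_0}+\eta^{-2})$. So the product is $O(1/\eta)$. The total weight of the fixed data is bounded, and the result follows. ∎

## 7. The main estimate

Call $s\in(0,1)$ *admissible* for $V$ if
$$\sup_{\omega,n,k}\ \sum_c\nu_k[c]^2\,r_c^{-s}<\infty,$$
where the sum is over all finite words that can start at position $k$. Since $\nu_k[c]\le(1-p_0)^{|c|}$ and $r_c\ge C_*^{-|c|}$, every $V>0$ has an admissible exponent.

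**Proposition 7.1.** *Let $s$ be admissible and $\varepsilon>0$. Let $\alpha>0$ be sufficiently small. For large $t$, put $\eta=t^\alpha$. Let $\mathcal W$ be the set of rooted words that satisfy $r_w\le\eta/t$ and have no proper prefix with this property. For all $\omega,n,m$ and $t/2\le|\tau|\le2t$,*
$$\sum_{w\in\mathcal W}\frac1{\mu_m(\Sigma_w)}\Big|\int_{\Sigma_w}e^{-i\tau E}\,d\mu_{n,m}(E)\Big|^2\lesssim\eta^{-s+\varepsilon}.$$

*Proof.* The sets $\Sigma_w$, $w\in\mathcal W$, partition $\Sigma$. We have $r_w\asymp\eta/t$ and $|w|\asymp\log t$. Put $L=\lceil3\log_2\eta\rceil$. For small $\alpha$, Proposition 6.2 applies with $\varepsilon/2$ to words of length $|w|-L$.

Group the words of $\mathcal W$ by their length $k$ and their suffix $d$ of length $L$. Fix one group, and one future $b$ that can follow $d$. For $w$ in the group, put
$$Z_w=e_w^{-1}(\Sigma_w)\subset[-\tfrac1{10},\tfrac1{10}],\qquad z_w=e_w^{-1}(wb),\qquad\Phi_w=\frac{e_w-e_w(z_w)}{e_w'(z_w)}.$$

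*Step 1: renormalization.* Let $(p_i)_{i\in\mathbb Z}$ be the left ends of the $j_k$-blocks. Let $p=p_i$ and $p'=p_{i'}$ belong to the blocks $B\ni n$ and $B'\ni m$. Let $\boldsymbol\mu$ be the matrix measure $(\mu_{p-\iota,p'-\iota'})_{\iota,\iota'\in\{0,1\}}$. On $Z_w$ define
$$d\Pi_w(z)=e_w'(z)^{-1}\,g_w(z)^{-1}\,d\boldsymbol\mu(e_w(z))\,g_w(z)^{-T}.$$

The eigenfunction expansion writes $\mu_{n,m}$ as the energy marginal of $u(n)u(m)\,d\varrho(E,u)$. Here $\varrho$ is a positive measure, independent of $n,m$, on pairs with $u\in\mathcal S_E$ real. By (5.2), $|\Pi_w|$ is bounded by a constant times the marginal of $\|u\|_B\|u\|_{B'}\,d\varrho$, read in the coordinate $z$. Hence it is bounded by a constant times $\sum_{n'\in B}\mu_{n'}+\sum_{m'\in B'}\mu_{m'}$.

Points of $Z_w$ whose codes have longest common prefix $wc$ are at distance $\asymp r_c$. So Proposition 5.1(a), used at both $n$ and $m$, and admissibility give
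$$\iint|z-z'|^{-s}\,d|\Pi_w|(z)\,d|\Pi_w|(z')\lesssim1. \tag{7.1}$$

Let the row vector $A_n(z)$ send $v$ to $\psi(n)$, where $H\psi=e_w(z)\psi$ and $\psi$ has Cauchy data $g_w(z)v$ at $p$. Define $A_m$ likewise, using $p'$. These vectors are holomorphic in $z$. Lemma 3.1 and (4.3) give $|A_n|^2\lesssim\mu_n(\Sigma_w)/r_w$, and likewise for $m$. On $\Sigma_w$,
$$d\mu_{n,m}=e_w'\,A_n\,d\Pi_w\,A_m^T .$$
Expand the coefficients of $d\Pi_w$ in Taylor series on $\mathbb D_1$ and apply Cauchy–Schwarz. This gives
$$\Big|\int_{\Sigma_w}e^{-i\tau E}d\mu_{n,m}\Big|^2\lesssim\mu_n(\Sigma_w)\,\mu_m(\Sigma_w)\ \Xi_w\big(\tau e_w'(z_w)\big), \tag{7.2}$$
where
$$\Xi_w(\xi)=\sum_{l\ge0}2^l\,\Big\|\int e^{-i\xi\Phi_w(z)}z^l\,d\Pi_w(z)\Big\|^2 .$$

*Step 2: the time average.* For a complex measure $\pi$, Gaussian majorization gives the classical bound [St]
$$\int_{|\xi|\le C\eta}|\widehat\pi(\xi)|^2d\xi\lesssim\eta\iint e^{-\eta^2(x-y)^2}d|\pi|\,d|\pi|\lesssim\eta^{1-s}\iint|x-y|^{-s}d|\pi|\,d|\pi| .$$
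The same bound holds for $\widehat\pi'$ when the support is bounded. The maps $\Phi_w$ are uniformly bi-Lipschitz. So (7.1) and the Sobolev inequality on unit intervals give
$$\sum_{q\in\mathbb Z,\ |q|\le C\eta}\ \sup_{[q,q+1]}\Xi_w\lesssim\eta^{1-s}. \tag{7.3}$$

*Step 3: words in one group have almost the same $\Xi_w$.* Fix $w^*$ in the group. We claim that
$$\Xi_w(\xi)\lesssim\Xi_{w^*}(\xi)+\eta^{-2}\qquad(|\xi|\le C\eta). \tag{7.4}$$

On $\ell^2(\mathbb Z;\mathbb C^2)$ define $(\mathcal L_w(z)v)_i=v_i-X_{i-1}v_{i-1}$. Here $X_i$ is $X_a^1(z,h_w(z))$ or $X_a^0(z,h_w(z))$, according to the type of the $i$-th block. Let $\zeta=e_w(z)\notin\Sigma$. We first show that
$$\|v\|\lesssim\Big(1+\frac{r_w}{\operatorname{dist}(\zeta,\Sigma)}\Big)\|\mathcal L_w(z)v\|. \tag{7.5}$$

We seek $\psi$ with Cauchy data $g_w(z)v_i$ at each $p_i$, and put $f=(H-\zeta)\psi$. By Lagrange's identity, the only constraint on $f$ in the block $[p_i,p_{i+1})$ is the following. For every solution $u$ of $Hu=\zeta u$, the sum of $fu$ over the block must equal the determinant of $g_w(z)(\mathcal L_wv)_{i+1}$ and the Cauchy data of $u$ at $p_{i+1}$.

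By (5.2), this linear functional of $u$ has norm $\lesssim r_w^{1/2}|(\mathcal L_wv)_{i+1}|$ for the $\ell^2$ norm on the block. So we can choose $f$ with $\|f\|\lesssim r_w^{1/2}\|\mathcal L_wv\|$. Lemma 3.1 shows that $\psi\in\ell^2$ and that
$$r_w^{-1/2}\|v\|\lesssim\|\psi\|+r_w^{-1}\|f\|\le\big(\operatorname{dist}(\zeta,\Sigma)^{-1}+r_w^{-1}\big)\|f\| .$$
This proves (7.5).

Let $\mathbf G(p,p')=\int(E-\zeta)^{-1}d\boldsymbol\mu(E)$ be the $2\times2$ matrix of Green functions, defined in the same way for any two sites. The sequence
$$\Psi(x)=\mathbf G(x,p')J+\delta_{x,p'}\operatorname{diag}(0,1)$$
satisfies $\Psi(x)-\mathsf T_{x-1}\Psi(x-1)=\delta_{x,p'}I$, where $\mathsf T_x$ is the one-step transfer matrix. Restrict it to the points $p_i$ and conjugate by $g_w$. This shows that $\mathcal L_w(z)$ has dense range, so it is invertible by (7.5). Since $g_w^TJg_w=J$, it also shows that
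$$(\mathcal L_w^{-1})_{ii'}J^{-1}-g_w^{-1}\mathbf G(p,p')g_w^{-T}$$
extends holomorphically to $\mathbb D_3$. By Cauchy's formula,
$$\int e^{-i\xi\Phi_w}z^l\,d\Pi_w=-\frac1{2\pi i}\oint_\Gamma e^{-i\xi\Phi_w(z)}z^l\,(\mathcal L_w(z)^{-1})_{ii'}J^{-1}\,dz, \tag{7.6}$$
for a contour $\Gamma$ enclosing $Z_w$ and no other point of $e_w^{-1}(\Sigma)$.

The words $w$ and $w^*$ both end with $d$. By (4.2), $\|\mathcal L_w-\mathcal L_{w^*}\|\lesssim2^{-L}$, and $Z_w,Z_{w^*}$ are within Hausdorff distance $O(2^{-L})$. Differentiating (4.1) and using Lemma 4.2 gives
$$e_w''/e_w'=\partial_z\log P_d(z,0)+O(\sigma(d))\quad\text{on }\mathbb D_1 .$$
The same holds for $w^*$, and $|z_w-z_{w^*}|\lesssim2^{-L}$. Hence $|\Phi_w-\Phi_{w^*}|\lesssim2^{-L}$ on $\mathbb D_1$.

Let $\Gamma$ bound the union of the grid squares of side $1/\eta$ that come within $1/\eta$ of $Z_{w^*}$. It has bounded length, and for large $\eta$ it is a valid contour for both words. On $\Gamma$ we have $|z|\le1/4$ and $|\operatorname{Im}\xi\Phi_w|\lesssim1$. By (7.5), both inverses have norm $O(\eta)$ there.

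By the resolvent identity, the integrals (7.6) for $w$ and $w^*$ differ by $O(4^{-l}\eta^22^{-L})=O(4^{-l}/\eta)$. This proves (7.4).

*Step 4: summation.* Put $\xi_w=\tau e_w'(z_w)$, so that $|\xi_w|\asymp\eta$. The condition $\xi_w\in[q,q+1]$ confines $\ell_k(wb)$ to an interval of length $O(1/\eta)$. Write $w=w'd$. Proposition 5.1(c), and Proposition 6.2 with the future $db$, give
$$\sum_{w\text{ in the group},\ \xi_w\in[q,q+1]}\mu_n(\Sigma_w)\lesssim\nu_{k-L}[d]\ \eta^{-1+\varepsilon/2}.$$
By (7.2)–(7.4), the group contributes $O(\nu_{k-L}[d]\,\eta^{-s+\varepsilon/2})$ to the sum in the proposition. Sum over $d$, and then over the $O(\log t)$ values of $k$. ∎

**Proof of Theorem A.** Take an admissible $s$ and $\varepsilon=s/2$. Since $\sum_{w\in\mathcal W}\mu_m(\Sigma_w)=1$, Cauchy–Schwarz and Proposition 7.1 give
$$|\langle\delta_n,e^{-itH}\delta_m\rangle|^2\lesssim|t|^{-\alpha s/2}$$
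for large $|t|$, uniformly in $\omega,n,m$. For bounded $t$, use unitarity. ∎

**Proposition 7.2.** *Let $s_1,s_2$ be admissible for $V_1,V_2$, with $s_1+s_2>1$. Let $\mu^1,\mu^2$ be single-site spectral measures of $H_{V_1,\omega_1}$ and $H_{V_2,\omega_2}$. Then $\mu^1*\mu^2$ is absolutely continuous.*

*Proof.* Choose $\varepsilon$ with $2\varepsilon<s_1+s_2-1$, and one $\alpha$ that works for both couplings. Let $\chi_t(x)=t\chi(tx)$, $t\in2^{\mathbb N}$, be Littlewood–Paley kernels, with $\widehat\chi_t$ supported in $t/2\le|\tau|\le2t$. Split $\mu^1=\sum_w\mu^1_w$ and $\mu^2=\sum_v\mu^2_v$ according to the partitions of Proposition 7.1.

Each $\mu^1_w*\mu^2_v$ is supported in an interval of length $O(\eta/t)$. The mass of $|\chi_t|$ outside $[-\eta/t,\eta/t]$ is $O(1/\eta)$. Hence
$$\|\chi_t*\mu^1*\mu^2\|_1\lesssim\eta^{-1}+(\eta/t)^{1/2}\sum_{w,v}\|\chi_t*\mu^1_w*\mu^2_v\|_2 .$$
By Cauchy–Schwarz, Plancherel and Proposition 7.1, the square of the last sum is at most a constant times
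$$\int_{t/2\le|\tau|\le2t}\ \sum_w\frac{|\widehat{\mu^1_w}(\tau)|^2}{\mu^1_w(\mathbb R)}\ \sum_v\frac{|\widehat{\mu^2_v}(\tau)|^2}{\mu^2_v(\mathbb R)}\,d\tau\lesssim t\,\eta^{-s_1-s_2+2\varepsilon}.$$
So $\|\chi_t*\mu^1*\mu^2\|_1$ decays like a power of $t$. The Littlewood–Paley series of $\mu^1*\mu^2$ therefore converges in $L^1$. ∎

## 8. Weak coupling

**Proposition 8.1.** *Every $s\in(0,1)$ is admissible for all sufficiently small $V>0$.*

*Proof.* Fix $\varepsilon>0$. We show that for small $V$,
$$\nu_k[c]\lesssim\varphi^{-(1-\varepsilon)N|c|},\qquad\sum_{|c|=l}r_c^{-1}\lesssim\varphi^{(2+\varepsilon)Nl}. \tag{8.1}$$
As before, $N$ and the implicit constants may depend on $V$. Given (8.1), Hölder's inequality yields
$$\sum_{|c|=l}\nu_k[c]^2r_c^{-s}\le\Big(\sum_{|c|=l}\nu_k[c]^2\Big)^{1-s}\Big(\sum_{|c|=l}\nu_k[c]^2r_c^{-1}\Big)^s\lesssim\varphi^{Nl(3\varepsilon s-(1-\varepsilon)(1-s))}.$$
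This is summable in $l$ when $\varepsilon$ is small.

*The first bound.* Write the pairs $(M_j,M_{j-1})$ in bases orthonormal for $|\cdot|_j$. By Lemma 3.2(a), they form a bounded set as $V\le1$, $E\in\Sigma_V$ and $j\ge6$ vary.

Let $(A,B)$ be a limit of such pairs as $V\to0$. By (F2) and (F4), $A$ and $B$ have a common eigenvector, and their traces lie in $[-2,2]$. If the common eigenline is not real, they are simultaneously diagonalizable with unimodular eigenvalues. If it is real, they are simultaneously triangular and unipotent up to sign. In both cases they commute, and every word in them has trace in $[-2,2]$.

Let $W_i$ be the product of these matrices along $i$ consecutive letters of a sequence in $\Omega$, starting from a fixed place. Balance gives $W_i^2=(AB^{-1})^eW_{2i}$ with $e\in\{0,\pm1\}$. As in Gordon's lemma, Cayley–Hamilton gives $|v|\le2|W_iv|+C|W_{2i}v|$. Therefore
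$$\sum_{i=1}^{2q}|W_iv|^2\ge c_0\,q\,|v|^2,$$
with an absolute constant $c_0>0$. The same holds for the inverse products in the backward direction. For fixed $q$, compactness gives these bounds with $c_0/2$ for the actual pairs, once $V$ is small.

A $(j+l)$-block consists of $\asymp\varphi^l$ $j$-blocks. So for some $q\asymp\varphi^l$, each of them has $2q$ others on one side within it. Using Lemma 3.2(a) again, we get
$$\|u\|^2_{B_{j+l}(n)}\ge c_0'\,\varphi^l\,\|u\|^2_{B_j(n)}$$
for each large $l$ and all $V$ small in terms of $l$. The constant $c_0'$ is absolute. Fix $l$ with $c_0'\varphi^{\varepsilon l}\ge1$ and iterate. Proposition 5.1(a) gives the first bound in (8.1).

*The second bound.* On the cylinder $c$ we have $r_c^{-1}\asymp\|DF^{|c|}|_{E^u}\|$. By the variational principle,
$$\lim_{l\to\infty}\frac1{Nl}\log\sum_{|c|=l}r_c^{-1}\le\sup_{\mathfrak m}\big(h(\mathfrak m)+\chi(\mathfrak m)\big).$$
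The supremum is over $T$-invariant probability measures on $\Lambda$. Here $h$ is the entropy, and $\chi$ is the integrated top Lyapunov exponent of $DT$ on $\mathbb R^3$.

By the coding, the orbit of some spectral energy accumulates on all of $\Lambda$. So $\Lambda\subset[-2-V,2+V]^3$ by (F2).

The function $\chi$ is upper semicontinuous, being an infimum of continuous functions. Newhouse's theorem [Ne] says that entropy is upper semicontinuous for a $C^\infty$ self-map of a compact manifold. We apply it to a map of the 3-sphere that agrees with $T$ on $[-3,3]^3$. It therefore suffices to prove $h+\chi\le2\log\varphi$ for ergodic measures on $S_0\cap[-2,2]^3$.

This set is the image of the torus under
$$(a,b)\mapsto(2\cos(a+b),\,2\cos a,\,2\cos b).$$
The map semiconjugates $(a,b)\mapsto(a+b,a)$ to $T$, so $h\le\log\varphi$. It is an immersion away from four points.

If the measure gives the images of those points no mass, its tangential exponents are $\pm\log\varphi$, by recurrence. The third exponent is $0$, since $|\det DT|=1$. Hence $\chi=\log\varphi$.

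The four exceptional points are $(2,2,2)$ and its images under changes of two signs. These sign changes commute with $T^3$. The eigenvalues of $DT(2,2,2)$ are $-1$ and $\varphi^{\pm2}$. So a measure on these points has $h=0$ and $\chi=2\log\varphi$. This proves (8.1). ∎

**Proof of Theorem C.** Doubling was proved in Section 3. The energy bound follows from Proposition 8.1 and Proposition 5.1(a) with $k=0$, as in (7.1). ∎

**Proof of Theorem B.** The spectral measure of $\delta_{(n_1,\dots,n_d)}$ is the convolution of the $d$ one-dimensional spectral measures.

In cases 1 and 2, Proposition 8.1 provides admissible exponents with $s_1+s_2>1$. By Proposition 7.2, the convolution of the first two factors is absolutely continuous, and hence so is the full convolution. In case 3, Theorem A shows that the Fourier transform of the convolution is in $L^2$.

Thus every vector of the standard basis lies in the absolutely continuous subspace. ∎
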